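# Low-Degree Estimation Bounds from the Low-Degree Likelihood Ratio: An RKHS Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds for polynomial tests follow from an explicit quantity, the norm of the low-degree likelihood ratio. Lower bounds for polynomial estimators have required separate calculations for each model, and the known general reductions between the two tasks rest on a conjecture. We prove an unconditional implication. It holds for every planted distribution with a Gaussian or product Bernoulli null, provided that the observation contains a fixed, arbitrarily small amount of noise. Up to logarithmic factors, testing quantities of degree $D^{3/2}$ control all estimators of degree $D$. The proof identifies the conditional second moment of an estimator with a squared norm in a reproducing kernel Hilbert space (RKHS), and shows that this function has an approximate polynomial inverse of dimension-free degree. For Gaussian additive models with an arbitrary bounded prior, we obtain a low-degree version of the I-MMSE bound that preserves sharp thresholds. For sparse correlated Erdős–Rényi graphs, we prove that low-degree polynomials cannot estimate the vertex correspondence below Otter's threshold.

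**Index Terms.** Low-degree polynomials, minimum mean squared error, likelihood ratio, RKHS, Barankin bound, Gaussian additive model, graph matching.

## I. Introduction

Let $\theta$ be a bounded random vector that is to be estimated from a high-dimensional observation $Y$. We ask how small the mean squared error (MSE) can be when the estimator is a polynomial in $Y$ of degree at most $D$. Such estimators can approximate many spectral and message passing methods, and lower bounds for them are a standard form of evidence for computational hardness [1]–[3].

The corresponding testing problem has a general solution. The best polynomial statistic, normalized under the null law, is the projection of the likelihood ratio onto low degrees. Its norm can be read off from an orthonormal basis [1], [2]. An estimator is instead normalized under the planted law, for which no such basis is usually available. A basic open problem is whether the explicit testing calculation nevertheless bounds the error of polynomial estimators.

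Existing bounds for estimation use joint cumulants [3], orthogonal expansions in the latent variables [4], or almost orthonormal bases [5]. Each method requires an analysis of the particular prior. For a family of Gaussian additive models, low-degree estimation is related to the Franz–Parisi potential in [6]. For rank-one matrices with i.i.d. priors, the exact low-degree MSE is determined in [7]–[9].

The closest work is that of Li [10], [11], who converts efficient estimators into tests in a largely model-independent way. The resulting lower bounds are conditional on a form of the low-degree conjecture. A recent comparison of these methods is given in [12]. Unconditional consequences of low-degree bounds for certain other tests are obtained in [13].

This paper makes three contributions. First, we solve the above problem for noisy planted models (Theorem VI.1). Let $(\theta',W')$ be an independent copy of the target and the noiseless data $(\theta,W)$, and let $\kappa_K$ be the reproducing kernel of the degree-$K$ polynomials under the null. We show that a degree-$D$ estimator can improve on the MSE of the zero estimator by at most

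$$
\Big(\mathsf E\big[\langle\theta,\theta'\rangle^{2k}\,\kappa_K(W,W')\big]\Big)^{1/(2k)}
$$

plus a small error. For fixed $k$ and a bounded low-degree likelihood ratio, $K$ is of order $D^{3/2}$ up to logarithmic factors. No independence, symmetry, or cumulant condition is imposed on the prior. This is a low-degree counterpart of the second moment method for information-theoretic estimation bounds [14].

Second, we specialize the result to Gaussian additive models (Theorem VII.1). The squared low-degree correlation is then controlled by the logarithm of the low-degree likelihood ratio at a slightly larger signal-to-noise ratio (SNR).

Third, we prove a lower bound for graph matching below Otter's threshold (Theorem VIII.1). To our knowledge, earlier low-degree results in this regime concern testing or are conditional.

Our formula for the conditional second moment of an estimator can be read in terms of the RKHS analysis of the linear Gaussian model by Jung, Schmutzhard, Hlawatsch, Ben-Haim, and Eldar [15], which builds on [16]. They express the Barankin bound at a reference point through an RKHS norm of the mean function, and evaluate this norm by derivatives. We let the reference point vary. For a polynomial estimator, the squared norm is then a positive polynomial that dominates all of its own derivatives. We show that one can divide by it approximately without leaving the class of low-degree polynomials. This removes the mismatch between the planted and null normalizations. Related comparisons between a polynomial and its derivatives are used for pseudorandom generators in [17].

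Sections II and III introduce the model and the low-degree quantities. Section IV develops the RKHS facts, and Section V constructs the approximate inverse. The general bound is proved in Section VI. Sections VII and VIII treat Gaussian additive models and graph matching.

*Notation and basic definitions.* The Euclidean norm of a vector or tensor is $|\cdot|$, and $\nabla^j\varphi$ is the tensor of all $j$th partial derivatives. The set $\mathcal P_D$ consists of the polynomials of total degree at most $D$, with values in the Euclidean space indicated by the context. We write $\|\varphi\|_q=(\mathsf E_Q|\varphi|^q)^{1/q}$, where $Q$ is the null law. The letter $C$ denotes an absolute constant whose value may change. In particular, it does not depend on any dimension.

## II. The Noisy Planted Model

Let $(\theta,W)$ have an arbitrary joint law, where $\theta$ takes values in a Euclidean space and $|\theta|\le1$. Fix $t\in(0,1)$. The *noisy planted model* (NPM) has two versions.

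In the *Gaussian NPM*, $W\in\mathbb R^d$ has finite moments of all orders, the null is $Q=\mathcal N(0,I)$, and

$$
Y=tW+\sigma Z,\qquad \sigma=\sqrt{1-t^2},
$$

with $Z\sim Q$ independent of $(\theta,W)$. We put $\nu=1/\sigma$.

In the *binary NPM*, $W\in\{0,1\}^d$, and $Q$ is a product of Bernoulli laws with parameters $p_i\in[p,1-p]$, where $0<p\le 1/2$. The vector $Y$ is obtained by independently keeping each entry of $W$ with probability $t$ and otherwise redrawing it from $Q$. We put $\nu=(1-t)^{-2}\log(2/p)$.

In the applications below, the noise only changes the signal strength by a factor that can be taken arbitrarily close to one. It therefore does not move a threshold.

## III. Basic Elements of Low-Degree Estimation and Testing

Following [3], the *degree-$D$ correlation* is

$$
\mathrm{Corr}_D=\sup\big\{\mathsf E\langle\theta,f(Y)\rangle:\ f\in\mathcal P_D,\ \mathsf E|f(Y)|^2\le1\big\}.
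$$

Optimizing the scale of $f$ gives

$$
\mathrm{Corr}_D^2=\sup_{f\in\mathcal P_D}\mathsf E\big[2\langle\theta,f(Y)\rangle-|f(Y)|^2\big]
=\mathsf E|\theta|^2-\inf_{f\in\mathcal P_D}\mathsf E|f(Y)-\theta|^2. \tag{1}
$$

Thus an upper bound on $\mathrm{Corr}_D$ is a lower bound on the MSE.

The testing quantities use the null normalization. For a bounded function $\Theta$ of $\theta$, let

$$
\mathrm{Adv}_K(\Theta)=\sup\big\{\mathsf E\langle\Theta,v(W)\rangle:\ v\in\mathcal P_K,\ \|v\|_2\le1\big\}.
$$

Let $\{h_a\}$ be the orthonormal Hermite or Fourier–Walsh basis of $L^2(Q)$, and put $\kappa_K(w,w')=\sum_{\deg h_a\le K}h_a(w)h_a(w')$. Orthogonal projection yields

$$
\mathrm{Adv}_K(\Theta)^2=\sum_{\deg h_a\le K}\big|\mathsf E[\Theta\, h_a(W)]\big|^2
=\mathsf E\big[\langle\Theta,\Theta'\rangle\,\kappa_K(W,W')\big]. \tag{2}
$$

In particular, $\mathrm{Adv}_K(1)$ is the norm of the low-degree likelihood ratio. For $r\ge2$ we also use the variant

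$$
M_{K,r}=\sup\big\{\mathsf E\,v(W):\ v\in\mathcal P_K,\ \|v\|_{r/(r-1)}\le1\big\}.
$$

The main case is $r=2$, where $M_{K,2}=\mathrm{Adv}_K(1)$.

## IV. RKHS Fundamentals

### A. The RKHS Associated with a Gaussian Observation

Consider the observation $x+\sigma Z$ with parameter $x\in\mathbb R^d$. At a reference point $x_0$, the inner products of the likelihood ratios form the kernel

$$
R_{x_0}(x_1,x_2)=\exp\big(\langle x_1-x_0,\,x_2-x_0\rangle/\sigma^2\big).
$$

Denote its RKHS by $\mathcal H_{x_0}$. The minimum variance at $x_0$ among estimators with mean function $\gamma$ is $\|\gamma\|^2_{\mathcal H_{x_0}}-|\gamma(x_0)|^2$, and suitably scaled monomials in $x-x_0$ form an orthonormal basis [15, Sec. IV]. Since the Gaussian shift family is complete, each estimator attains the bound for its own mean function. For $f\in\mathcal P_D$ and $\gamma(x)=\mathsf Ef(x+\sigma Z)$, this reads

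$$
\mathsf E|f(x_0+\sigma Z)|^2=\|\gamma\|_{\mathcal H_{x_0}}^2=\sum_{j=0}^D\frac{\sigma^{2j}}{j!}\,|\nabla^j\gamma(x_0)|^2. \tag{3}
$$

Equivalently, (3) is Parseval's identity for the Hermite expansion of $z\mapsto f(x_0+\sigma z)$.

### B. Dependence on the Reference Point

We call a real polynomial $S$ *$\Lambda$-regular* if it is everywhere positive, has degree at most $\Lambda^2$, and satisfies

$$
|\nabla^jS|\le\Lambda^jS\qquad\text{on }\mathbb R^d,\text{ for all }j\ge1.
$$

**Lemma IV.1.** *Let $D,k\ge1$ be integers, let $f\in\mathcal P_D$ be nonzero, and put*

$$
F(w)=\mathsf Ef(tw+\sigma Z),\qquad N(w)=\mathsf E|f(tw+\sigma Z)|^2.
$$

*Then $|F|^2\le N$. Furthermore, $N^k$ and $1+s^2N$, for any real $s$, are $\Lambda$-regular with $\Lambda=2k\sqrt D/\sigma$.*

*Proof.* The first claim is Jensen's inequality, and $N>0$ because $f\neq0$. By (3), $N(w)=|J(tw)|^2$ with $J=(\sigma^j\nabla^j\gamma/\sqrt{j!})_{j\le D}$. We have

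$$
|\nabla^iJ|^2=\sigma^{-2i}\sum_{j=i}^D\frac{j!}{(j-i)!}\,\frac{\sigma^{2j}}{j!}|\nabla^j\gamma|^2\le(D/\sigma^2)^i|J|^2 .
$$

The Leibniz rule gives $|\nabla^iN|\le(2\sqrt D/\sigma)^iN$, and a second application gives $|\nabla^iN^k|\le\Lambda^iN^k$. The bound for $1+s^2N$ follows from the bound for $N$. Both degrees are at most $2kD\le\Lambda^2$. ∎

## V. Polynomial Inversion of the RKHS Norm

A regular polynomial may vary over many orders of magnitude, so its reciprocal has to be approximated in relative error. In this section $Q=\mathcal N(0,I)$.

**Theorem V.1.** *Let $\Lambda\ge2$, $r\ge2$, and $q=2r/(r-1)$, and let $m\ge\max\{5,\log_2\Lambda\}$ be an integer. For every $\Lambda$-regular $S$, there is a real polynomial $u$ with*

$$
\deg u\le C(m\Lambda)^{2+2/r},\qquad \|1-uS\|_q\le2^{-m}.
$$

We fix these parameters for the rest of the section. Note that $2<q\le4$ and $1-2/q=1/r$. Let $L=-\Delta+x\cdot\nabla$, which multiplies a Hermite polynomial of degree $j$ by $j$. For complex-valued $\varphi$, put $\|\varphi\|_S=\|S\varphi\|_q$. Define

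$$
\vartheta=\arccos\Big(\frac1r+\frac1m\Big)\in\Big(\frac\pi4,\frac\pi2\Big),\qquad \beta=\frac{\pi}{2\vartheta}\in(1,2),\qquad a=2m^2\Lambda^2 .
$$

On $[0,0.7]$, the function $c\mapsto\pi/(2\arccos c)$ is convex and has derivative at most $4$. Its values at $0$ and $1/2$ are $1$ and $3/2$. Hence

$$
\beta\le1+\frac1r+\frac4m. \tag{4}
$$

### A. A Weighted Semigroup Bound

The first lemma combines Davies' method of exponential weights [18] with the sector of $L^q$-contractivity of the Ornstein–Uhlenbeck semigroup [19].

**Lemma V.2.** *For every polynomial $\varphi$ and every complex $z$ with $|\arg z|\le\vartheta$,*

$$
\|e^{-zL}\varphi\|_S\le e^{a\operatorname{Re}z}\|\varphi\|_S .
$$

*Proof.* Fix $|\psi|\le\vartheta$. Put $g=\exp(-se^{i\psi}L)\varphi$ and $I(s)=\|g\|_S^q$. Gaussian integration by parts gives

$$
I'(s)=-q\operatorname{Re}\Big(e^{i\psi}\,\mathsf E_Q\big[\nabla g\cdot\nabla(|g|^{q-2}\bar g\,S^q)\big]\Big),
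$$

where the dot product is bilinear. The function $|g|^{q-2}\bar g$ is continuously differentiable, with gradient

$$
\tfrac q2|g|^{q-2}\nabla\bar g+\tfrac{q-2}2|g|^{q-4}\bar g^2\nabla g .
$$

Since $\cos\psi-(1-2/q)\ge1/m$ and $|\nabla S|\le\Lambda S$,

$$
I'(s)\le q\,\mathsf E_Q\Big[S^q|g|^{q-2}\Big(-\frac{q}{2m}|\nabla g|^2+q\Lambda|g||\nabla g|\Big)\Big]\le\frac{q^2m\Lambda^2}{2}\,I(s).
$$

Thus $\|e^{-zL}\varphi\|_S\le\exp(2m\Lambda^2|z|)\|\varphi\|_S$. Finally, $|z|\le m\operatorname{Re}z$ in the sector. ∎

Polynomials are dense in $L^q(S^q\,dQ)$, because this measure has finite exponential moments. Moreover, $1/S(x)\le e^{\Lambda|x|}/S(0)$, so the space embeds continuously in $L^1(Q)$. For real $z\ge0$, the lemma therefore holds for the usual Ornstein–Uhlenbeck semigroup on all of $L^q(S^q\,dQ)$.

### B. Contraction Modulo Low Degrees

For an integer $K_0$, write $[\varphi]=\min_{u\in\mathcal P_{K_0}}\|\varphi-u\|_S$, allowing complex coefficients. The use of complex time to obtain decay at high degrees follows Mendel and Naor [20] and Eskenazis and Ivanisvili [21]. We need a weighted version.

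**Lemma V.3.** *If $0<\delta\le1/a$ and $K_0\ge36\,\delta^{-\beta}$, then $[e^{-\delta L}\varphi]\le\frac12[\varphi]$ whenever $\|\varphi\|_S<\infty$.*

*Proof.* First let $\varphi$ be a polynomial with $\|\varphi\|_S=1$ and Hermite components $\varphi_j$. Then

$$
[e^{-zL}\varphi]=H(e^{-z}),\qquad H(\zeta)=\Big[\sum_{j>K_0}\zeta^j\varphi_j\Big].
$$

We may assume $H\not\equiv0$. The logarithm of a seminorm of a holomorphic function is subharmonic. Hence so are $\log(H(\zeta)/|\zeta|^{K_0})$ and

$$
h(z)=\log H(e^{-z})-a\operatorname{Re}z .
$$

By Lemma V.2, $h\le0$ on the sector $|\arg z|\le\vartheta$.

Put $c_0=\pi\cot\vartheta$. Every point of the circle $|\zeta|=e^{-c_0}$ equals $e^{-z}$ for some $z=c_0+iy$ with $|y|\le\pi$, and this $z$ lies in the sector. Thus $H\le e^{ac_0}$ on the circle. The maximum principle in the enclosed disc, applied to $\log(H(\zeta)/|\zeta|^{K_0})$, gives

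$$
h(z)\le-K_0(\operatorname{Re}z-c_0)\qquad\text{for }\operatorname{Re}z\ge c_0 .
$$

Now truncate the sector at radius $R=2\pi/\sin\vartheta<9$. On the arc $z=Re^{i\psi}$ we have $\operatorname{Re}z\ge2c_0$, so that

$$
h(z)\le-\tfrac12K_0R\cos\psi,\qquad \operatorname{Re}z^\beta=R^\beta\cos(\beta\psi)\le9R\cos\psi .
$$

On the two bounding rays, $\operatorname{Re}z^\beta=0$. Hence $h(z)+K_0\operatorname{Re}z^\beta/18$ is nonpositive on the boundary of the truncated sector, and therefore inside it. At $z=\delta$ we obtain

$$
[e^{-\delta L}\varphi]\le\exp(a\delta-K_0\delta^\beta/18)\le\tfrac12 .
$$

By density, $[e^{-\delta L}\varphi]\le\frac12\|\varphi\|_S$ for all $\varphi$. Apply this to $\varphi-u$ with $u\in\mathcal P_{K_0}$, and use that $e^{-\delta L}$ preserves $\mathcal P_{K_0}$. ∎

### C. Smoothness of the Reciprocal

We use Meyer's inequality in the following form [22, Sec. 1.5]. Let $U=(U_1,\dots,U_d)$, where the $U_i$ are smooth functions into a common Euclidean space. Then

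$$
\|\nabla^*U\|_4\le C_0\big(\|U\|_4+\|\nabla U\|_4\big),\qquad \nabla^*U=\sum_i(x_iU_i-\partial_iU_i), \tag{5}
$$

with an absolute constant $C_0\ge1$.

**Lemma V.4.** *We have $\|L^m(1/S)\|_S\le(80C_0m^2\Lambda^2)^m$.*

*Proof.* Put $b=4m\Lambda$. We claim that $S|\nabla^j(1/S)|\le b^j$ for $j\le2m$. This is clear for $j=0$. Differentiating $S\cdot(1/S)=1$ and using induction gives

$$
S|\nabla^j(1/S)|\le\sum_{i=1}^j\binom ji\Lambda^ib^{j-i}=b^j\big((1+\Lambda/b)^j-1\big)\le b^j .
$$

Next let $s_j(\varphi)=\|S\nabla^j\varphi\|_4$. We have $\nabla^jL=(L+j)\nabla^j$, and for tensor-valued $\Phi$,

$$
S\,L\Phi=\nabla^*(S\nabla\Phi)+\sum_i\partial_iS\,\partial_i\Phi .
$$

Therefore (5) yields

$$
s_j(L\varphi)\le C_0\,s_{j+2}(\varphi)+3C_0\Lambda\, s_{j+1}(\varphi)+j\,s_j(\varphi).
$$

Induction on $i$ now gives $s_j(L^i(1/S))\le(5C_0b^2)^ib^j$ whenever $j+2i\le2m$. Take $j=0$ and $i=m$, and recall that $q\le4$. ∎

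*Proof of Theorem V.1.* Choose $\delta=(900C_0m^2\Lambda^2)^{-1}$ and $K_0=\lceil36\,\delta^{-\beta}\rceil$. Lemma V.3 implies $[\varphi]\le2[(I-e^{-\delta L})\varphi]$ for every $\varphi$. All derivatives of $1/S$ grow at most exponentially, so we may use the identity $I-e^{-\delta L}=\int_0^\delta e^{-sL}L\,ds$ repeatedly. By Lemmas V.2 and V.4,

$$
[1/S]\le2^m\|(I-e^{-\delta L})^m(1/S)\|_S\le(2e\delta)^m(80C_0m^2\Lambda^2)^m\le2^{-m}.
$$

Let $u$ be the real part of a minimizing polynomial. By (4), $K_0\le C(m\Lambda)^{2+2/r+8/m}$. The factor $(m\Lambda)^{8/m}$ is bounded because $m\ge\log_2\Lambda$. ∎

## VI. Lower MSE Bounds for the NPM

### A. The General Bound

**Theorem VI.1.** *There is an absolute constant $C$ with the following property. Consider a Gaussian or binary NPM, integers $D,k,K\ge1$, and real numbers $r\ge2$, $M\ge1$, and $0<\eta\le1/2$. Suppose that $M_{K,r}\le M$ and*

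$$
K\ge C\Big[k^2\nu^2D\,\log^2\frac{k\nu DM}{\eta}\Big]^{1+1/r}. \tag{6}
$$

*Then*

$$
\mathrm{Corr}_D^2\le\mathrm{Adv}_K(\theta)+\eta \tag{7}
$$

*and*

$$
\mathrm{Corr}_D^{2k}\le\mathrm{Adv}_K(\theta^{\otimes2k})+\eta
=\Big(\mathsf E\big[\langle\theta,\theta'\rangle^{2k}\kappa_K(W,W')\big]\Big)^{1/2}+\eta. \tag{8}
$$

For $r=2$, the hypothesis is the usual bound on the low-degree likelihood ratio. Since $M$, $1/\eta$, and $1/p$ enter (6) only logarithmically, the theorem allows diverging likelihood ratios, very small correlations, and sparse graphs. It can also be applied conditionally on side information, in which case the estimator may depend arbitrarily on that information.

### B. Proof for the Gaussian NPM

Put $\Lambda=2k\nu\sqrt D$. We first show that the testing quantities control certain bounded rational functions.

**Lemma VI.2.** *Under the hypotheses of Theorem VI.1, let $S$ be $\Lambda$-regular, and let $\Psi$ be a vector-valued polynomial of degree at most $\Lambda^2$ with $|\Psi|\le S$. If $|\Theta|\le1$, then*

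$$
\mathsf E\Big\langle\Theta,\frac{\Psi(W)}{S(W)}\Big\rangle\le\mathrm{Adv}_K(\Theta)+\eta .
$$

*Proof.* The left side is at most one, so we may assume $\mathrm{Adv}_K(\Theta)\le1$. Let $u$ be given by Theorem V.1 with $m=\lceil\log_2(8\Lambda M/\eta)\rceil$. By (6), both $u\Psi$ and $(1-uS)^2$ have degree at most $K$. Write

$$
\frac\Psi S=u\Psi+\frac\Psi S\,(1-uS).
$$

Since $\|u\Psi\|_2\le\|uS\|_2\le1+2^{-m}$, the first term contributes at most $\mathrm{Adv}_K(\Theta)+2^{-m}$. The second contributes at most

$$
\Big(\mathsf E\big[(1-uS)^2(W)\big]\Big)^{1/2}\le\Big(M\,\|(1-uS)^2\|_{r/(r-1)}\Big)^{1/2}\le2^{-m}\sqrt M .
$$

The two errors sum to at most $\eta$. ∎

Let $f\in\mathcal P_D$ be nonzero, and let $F$ and $N$ be as in Lemma IV.1, evaluated at $W$. Then $\mathsf E\langle\theta,f(Y)\rangle=\mathsf E\langle\theta,F\rangle$ and $\mathsf E|f(Y)|^2=\mathsf EN$.

To prove (8), use $2x-N\le x^2/N$ and Jensen's inequality:

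$$
\mathsf E\big[2\langle\theta,F\rangle-N\big]\le\mathsf E\frac{\langle\theta,F\rangle^2}{N}
\le\Big(\mathsf E\Big\langle\theta^{\otimes2k},\frac{F^{\otimes2k}}{N^k}\Big\rangle\Big)^{1/k}.
$$

By Lemma IV.1, we may apply Lemma VI.2 with $S=N^k$ and $\Psi=F^{\otimes2k}$. Taking the supremum in (1) gives (8).

To prove (7), normalize $f$ so that $\mathsf EN=1$, and put $s=\mathsf E\langle\theta,F\rangle$. Take $S=1+s^2N$ and $\Psi=2sF$, so that $|\Psi|\le S$. Then

$$
2s^2=\mathsf E\langle\theta,\Psi/S\rangle+\mathsf E\big[s^2N\langle\theta,\Psi/S\rangle\big]\le\mathrm{Adv}_K(\theta)+\eta+s^2 ,
$$

which gives (7). ∎

### C. Proof for the Binary NPM

We replace each noisy bit by a polynomial of a noisy Gaussian variable that has the same conditional mean and no larger conditional variance.

Choose $\tau_i$ so that a standard normal variable exceeds $\tau_i$ with probability $p_i$. Given $(\theta,W)$, draw independent standard normal variables $V_i$ conditioned on $\mathbf 1\{V_i>\tau_i\}=W_i$. If $W\sim Q$, then $V\sim\mathcal N(0,I)$.

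For $v\in\mathcal P_K$, the function $\mathsf E[v(V)\mid W]$ has degree at most $K$ in $W$. Conditional expectation also contracts every $L^q$ norm under the null. Hence $M_{K,r}$ and $\mathrm{Adv}_K(\Theta)$ do not increase when $W$ is replaced by $V$.

Let $\chi_i(w)=(w_i-p_i)/\sqrt{p_i(1-p_i)}$. Fix $i$ and expand $\chi_i(W)=\sum_{j\ge1}c_jh_j(V_i)$ in Hermite polynomials under the null, so that $\sum_jc_j^2=1$. Consider two standard normal variables with correlation $\varrho\in[0,1)$. The probability that both exceed $\tau_i$ has $\varrho$-derivative $e^{-\tau_i^2/(1+\varrho)}/(2\pi\sqrt{1-\varrho^2})$. Integrating from $\varrho$ to $1$ gives

$$
1-\sum_j\varrho^jc_j^2\le\frac{e^{-\tau_i^2/2}\arccos\varrho}{2\pi p_i(1-p_i)}\le C\sqrt{(1-\varrho)\log(2/p)} . \tag{9}
$$

The last step uses the Gaussian tail bounds $e^{-\tau_i^2/2}\le C(1+|\tau_i|)\,p_i(1-p_i)$ and $\tau_i^2\le2\log(1/p)$.

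Take $\ell=\lceil C\nu\rceil\ge2$ and $\varrho=1-1/\ell$. For $j>\ell$ we have $\varrho^j\le1-\varrho^j$. Thus, if the constant in $\ell$ is large enough, (9) implies

$$
\omega:=\sum_{j\le\ell}\varrho^jc_j^2\ge1-2\Big(1-\sum_j\varrho^jc_j^2\Big)\ge t .
$$

With an independent $Z\sim\mathcal N(0,I)$, define

$$
\widetilde Y=\sqrt\varrho\,V+\sqrt{1-\varrho}\,Z,\qquad
\xi_i=\frac t\omega\sum_{j\le\ell}\varrho^{j/2}c_jh_j(\widetilde Y_i).
$$

Under the null, $\mathsf E\xi_i=0$, $\mathsf E[\xi_i\chi_i(W)]=t$, and $\mathsf E\xi_i^2=t^2/\omega\le t$. The conditional law of $\xi_i$ given $W_i$ is the same under the null and planted laws. Also, the null probability of the value $W_i$ is $1/(1+\chi_i(W)^2)$. Therefore

$$
\mathsf E[\xi_i\mid W]=t\chi_i(W)=\mathsf E[\chi_i(Y)\mid W]
$$

and

$$
\operatorname{Var}(\xi_i\mid W)\le(t-t^2)\big(1+\chi_i(W)^2\big)\le(1-t)\big(1+t\chi_i(W)^2\big)=\operatorname{Var}(\chi_i(Y)\mid W).
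$$

Write a degree-$D$ estimator as a multilinear polynomial $f$ in the variables $\chi_i(Y)$. For independent inputs with mean vector $\mu$ and variances $v_i$, its mean is $f(\mu)$ and its second moment is

$$
\sum_{T\subseteq\{1,\dots,d\}}|\partial_Tf(\mu)|^2\prod_{i\in T}v_i .
$$

Conditioning on $(\theta,W)$ shows that $f(\xi)$ has the same correlation with $\theta$ as the original estimator, and no larger second moment. It is a polynomial of degree at most $\ell D$ in $\widetilde Y$.

We now apply the Gaussian case to $(\theta,V)$, with degree $\ell D$ and $\sigma=\ell^{-1/2}$. Since $\ell\le C\nu$, its degree condition follows from (6) after enlarging the constant. ∎

## VII. The Gaussian Additive Model

Let $Y=\sqrt\lambda X+Z$ and $\theta=X$, where $\lambda>0$ and $X$ has an arbitrary law on the unit ball. The squared norm of the low-degree likelihood ratio is [2]

$$
\mathcal L_K(\lambda)=\sum_{i=0}^K\frac{\lambda^i}{i!}\,\mathsf E\langle X,X'\rangle^i .
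$$

Every term is nonnegative, since $\mathsf E\langle X,X'\rangle^i=|\mathsf EX^{\otimes i}|^2$.

**Theorem VII.1.** *Let $0<\varepsilon\le1$ and $r\ge2$, and let $D,k,K\ge1$ be integers. Suppose that*

$$
\mathcal L_{2K}\big((1+\varepsilon)(r-1)\lambda\big)\le e^k,\qquad
K\ge C\Big[\frac{k^4D}{\varepsilon}\log^2\frac{(2+\lambda)D}{\varepsilon}\Big]^{1+1/r}.
$$

*Then*

$$
\mathrm{Corr}_D^2\le\frac{8k}{\varepsilon\lambda}.
$$

*Proof.* Put $\mu=\varepsilon\lambda/2$ and $\lambda_1=\lambda+\mu$. The model is a Gaussian NPM with $W=\sqrt{\lambda_1}X+Z_1$, where $Z_1$ is independent standard Gaussian noise. Here $t^2=\lambda/\lambda_1$ and $\nu^2\le3/\varepsilon$.

The degree-$i$ component of the low-degree likelihood ratio is proportional to $\lambda_1^{i/2}$. Nelson's inequality [23] states that $\|e^{-sL}\varphi\|_r\le\|\varphi\|_2$ when $e^{2s}=r-1$. Together with Hölder's inequality, it gives

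$$
M_{K,r}^2\le\mathcal L_K\big((r-1)\lambda_1\big)\le e^k .
$$

By the binomial theorem, $\lambda_1^i\mu^{j}/(i!\,j!)\le(\lambda_1+\mu)^{i+j}/(i+j)!$. Using (2) and $2k\le K$, we obtain

$$
\mathrm{Adv}_K(X^{\otimes2k})^2=\sum_{i\le K}\frac{\lambda_1^i}{i!}\,\mathsf E\langle X,X'\rangle^{i+2k}
\le\frac{(2k)!}{\mu^{2k}}\,\mathcal L_{2K}\big((1+\varepsilon)\lambda\big)
\le\Big(\frac{4\sqrt e\,k}{\varepsilon\lambda}\Big)^{2k}.
$$

Apply (8) with $M=e^{k/2}$ and $\eta=(2+\lambda)^{-k}$. Condition (6) follows from the hypothesis on $K$. Taking $k$th roots gives $\mathrm{Corr}_D^2\le4\sqrt e\,k/(\varepsilon\lambda)+1/\lambda$, which proves the claim. ∎

For unrestricted estimators, the I-MMSE relation [24] bounds the squared correlation by $2\log\mathcal L_\infty((1+\varepsilon)\lambda)/(\varepsilon\lambda)$. Theorem VII.1 is a truncated form of this bound. Two choices of $r$ are of interest.

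1. For $r=2$ and bounded $k$, the SNR changes only by the factor $1+\varepsilon$. A testing lower bound at degree $2K$ gives an estimation lower bound with the same SNR threshold, at degree $K^{2/3}$ up to logarithmic factors.

2. For $r=2+\log K$ and bounded $k$, both the degree and the SNR change only by logarithmic factors. Trade-offs between polynomially large degree and SNR thus keep their exponents.

As an example, let $X=xx^T$ for a random unit vector $x\in\mathbb R^n$, and let $\lambda=\tau n/2$. Suppose that, for constants $c$ and $v$,

$$
\mathsf E\langle x,x'\rangle^{2i}\le c\,(2i-1)!!\,(v/n)^i\qquad\text{for }i\le2K .
$$

If $(1+\varepsilon)\tau v<1$, then $\mathcal L_{2K}((1+\varepsilon)\lambda)\le c\,(1-(1+\varepsilon)\tau v)^{-1/2}$. Hence, for fixed $0<\tau<1/v$, we have $\mathrm{Corr}_D^2=O(1/n)$ up to degrees of order $K^{2/3}/\log^2(nK)$. The entries of $x$ may be dependent. For i.i.d. priors, [9] determines the limiting MSE over a larger range of degrees.

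## VIII. The NPM View of Graph Matching

### A. Graph Matching Fundamentals

Let $A\sim G(n,p)$, and let $\pi$ be an independent uniform permutation of the vertices, with permutation matrix $\Pi$. Independently for each vertex pair $e$, let $B_{\pi(e)}$ equal $A_e$ with probability $\rho$ and a fresh Bernoulli$(p)$ variable otherwise. The task is to estimate $\Pi$ from the graphs $A$ and $B$.

The number of unlabeled trees with $j$ edges is $\alpha^{-(1+o(1))j}$, where $\alpha\approx0.338$ is Otter's constant [25]. For $\rho^2>\alpha$ and sufficiently large average degree, efficient matching algorithms are known [26], [27]. For sparse graphs with $\rho^2<\alpha$, Ding, Du, and Li [28] proved a low-degree lower bound for testing. Li [10] obtained hardness of partial matching under a form of the low-degree conjecture.

### B. A Lower MSE Bound

**Theorem VIII.1.** *Fix $\rho>0$ with $\rho^2<\alpha$. Let $p=p_n\in[1/n,1/2]$ and $D=D_n\ge1$ satisfy*

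$$
\log(D\log n)\cdot\log(npD\log n)=o(\log n). \tag{10}
$$

*Then*

$$
\mathsf E|f(A,B)-\Pi|^2\ge(1-o(1))\,n ,
$$

*uniformly over all estimators $f$ that, for each fixed $A$, are polynomials of degree at most $D$ in $B$.*

The zero estimator has error $n$, so the bound is asymptotically exact. For polylogarithmic average degree, (10) allows every $D=\exp(o(\sqrt{\log n}))$. The dependence on $A$ is unrestricted.

The expansion in unlabeled graphs used below appears in [29], and the idea of separating graphs with dense parts is from [28]. We control those graphs by a first moment bound.

*Proof.* Choose $\rho_0>\rho$ and $g>1$ with $y=\rho_0^2g^2<\alpha$. Let $W$ be generated like $B$, but with correlation $\rho_0$. Conditionally on $A$, we have a binary NPM with $\theta=\Pi/\sqrt n$, $t=\rho/\rho_0$, and $\nu=O(\log n)$.

We will use Theorem VI.1 with $k=1$, $r=2$, and $M=1/\eta=\log n$. Let $K$ be the smallest integer satisfying (6). Then $\log K=O(\log(D\log n))$, and (10) gives

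$$
\log K\cdot\log(npK)=o(\log n). \tag{11}
$$

*Expansion.* For an edge set $T$, put $\chi_T=\prod_{e\in T}\chi_e$. Then $\mathsf E[\chi_{\pi T}(W)\mid A,\pi]=\rho_0^{|T|}\chi_T(A)$. Let $H$ range over unlabeled graphs without isolated vertices and with $|H|\le K$ edges, including the empty graph. Let $n_H$ be the number of copies of $H$ in the complete graph. For $\Theta\in\{1,\theta\}$, formula (2) conditional on $A$ becomes

$$
\mathrm{Adv}_K(\Theta)^2=\sum_H\rho_0^{2|H|}|U_H|^2,\qquad
U_H=\sum_{T\cong H}\chi_T(A)\,c_T ,
$$

where $c_T=\big(\mathsf E[\Theta\,\mathbf 1\{\pi T=T'\}]\big)_{T'\cong H}$. Each event $\pi T=T'$ has probability $1/n_H$, so $|c_T|^2\le1/n_H$.

Given $\pi T=T'$, the mean of $\Pi$ consists of a doubly stochastic block of size at most $2|H|$ and a uniform block. Its squared norm is at most $2|H|+1$. By orthonormality of the $\chi_T(A)$,

$$
\mathsf E|U_H|^2\le1\quad\text{for }\Theta=1,\qquad
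\mathsf E|U_H|^2\le\frac{2|H|+1}{n}\quad\text{for }\Theta=\theta. \tag{12}
$$

Let $J$ be the union of the components of $H$ that have more edges than vertices. Write $v(J)$ for its number of vertices, and put $x(H)=|J|-v(J)\ge0$. Call $H$ *light* if $(4K^2)^{x(H)}\le g^{|H|}$, and *heavy* otherwise.

*Light graphs.* A pseudoforest is a graph whose components each contain at most one cycle. Summing over unlabeled pseudoforests without isolated vertices gives

$$
\Gamma:=\sum_{H_0}y^{|H_0|}=\prod_{H_1}\big(1-y^{|H_1|}\big)^{-1},
$$

where $H_1$ runs over trees with at least one edge and connected unicyclic graphs. A connected unicyclic graph with $j$ edges arises from a tree by adding one of at most $j^2$ edges. Since $y<\alpha$, Otter's estimate shows that $\Gamma<\infty$.

Every $H$ arises from a spanning pseudoforest without isolated vertices by adding $x(H)$ edges, with at most $2K^2$ choices for each. Put $c_g=\sup_{j\ge0}(2j+1)g^{-j}$. Then

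$$
\sum_{H\text{ light}}(2|H|+1)\rho_0^{2|H|}\le c_g\sum_Hy^{|H|}(4K^2)^{-x(H)}\le c_g\Gamma\sum_{x\ge0}2^{-x}=O(1). \tag{13}
$$

*Heavy graphs.* Group the copies $T$ of $H$ according to the copy $I$ of $J$ formed by their dense components. If $n_I$ copies correspond to $I$, then

$$
U_H=\sum_I\chi_I(A)\,U_{H,I},\qquad \mathsf E|U_{H,I}|^2\le n_I/n_H ,
$$

where $U_{H,I}$ depends only on edges outside $I$. We have $\mathsf E|\chi_e(A)|\le2\sqrt p$, there are at most $n^{v(J)}$ choices of $I$, and $\sum_In_I=n_H$. Independence and the Cauchy–Schwarz inequality give

$$
\mathsf E|U_H|\le(4p)^{|J|/2}\sum_I\sqrt{n_I/n_H}\le\big(n^{v(J)}(4p)^{|J|}\big)^{1/2}\le\big(n^{-x(H)}(4np)^{|H|}\big)^{1/2}.
$$

A heavy graph satisfies $x(H)>|H|\log g/\log(4K^2)$. There are at most $(2K^2)^j$ graphs $H$ with $j\le K$ edges. Hence, by (11),

$$
\sum_{H\text{ heavy}}\mathsf E|U_H|\le\sum_{j\ge1}\Big(16K^4np\cdot n^{-\log g/\log(4K^2)}\Big)^{j/2}=o(1). \tag{14}
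$$

*Combining the bounds.* We have

$$
\mathsf E_A\,\mathrm{Adv}_K(\Theta)\le\Big(\sum_{H\text{ light}}\rho_0^{2|H|}\,\mathsf E|U_H|^2\Big)^{1/2}+\sum_{H\text{ heavy}}\mathsf E|U_H| .
$$

By (12)–(14), this is $O(1)$ for $\Theta=1$ and $o(1)$ for $\Theta=\theta$. Markov's inequality shows that $\mathrm{Adv}_K(1)\le\log n$ with probability $1-o(1)$. On that event (7) applies, and on its complement $\mathrm{Corr}_D^2\le1$. Thus $\mathsf E_A\,\mathrm{Corr}_D^2=o(1)$. Applying (1) conditionally on $A$ and multiplying by $n$ proves the theorem. ∎

## IX. Conclusion

We showed that low-degree testing calculations yield unconditional lower bounds for low-degree estimation in every noisy planted model with a Gaussian or product Bernoulli null. The RKHS expression for the second moment of an estimator supplies a normalizing polynomial, and the regularity of that polynomial allows it to be inverted at low degree. The resulting bound depends on the prior only through an explicit two-replica expectation. It gives an I-MMSE bound for arbitrary bounded priors in Gaussian noise, and it establishes the low-degree hardness of sparse graph matching below Otter's threshold.

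Two questions remain. We do not know whether the exponent $3/2$ for $r=2$ can be lowered to $1$ without a loss in SNR. Also, (6) requires the logarithm of the low-degree likelihood ratio to be at most a small power of $K$. When testing is much easier than estimation, one would first have to condition on the statistics responsible for detection, and a general rule for choosing them is still missing.
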